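\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\B{\mathfrak{B}}
\def\N{\mathfrak{N}}
\def\Rig{\mathcal{R}}
\def\Mr{M^{\mathrm{reg}}}
\def\Mf{M^{\mathrm{free}}}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dvg{div}
\DeclareMathOperator\Hess{Hess}

\begin{document}
\title{The image of the K-contact moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lejmi and Upmeier showed that the transverse Hermitian scalar curvature of $K$-contact structures is a moment map. We determine its image on every closed $K$-contact manifold of dimension at least $5$. The image is cut out by a stability inequality for convex functions on the moment polytope of the Reeb torus. We characterize the Hermitian Ricci forms in the same way.

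In the quasi-regular case, and on closed symplectic manifolds of dimension at least $4$, only the cohomological constraints remain. In particular, all these manifolds carry compatible metrics of constant Hermitian scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

By work of Fujiki~\cite{fuj} and Donaldson~\cite{don}, the Hermitian scalar curvature is a moment map for the action of the Hamiltonian group of a closed symplectic manifold on its compatible almost-complex structures. He~\cite{he} carried this picture over to Sasakian manifolds. The main theorem of Lejmi--Upmeier~\cite{lu} extends it to the space $\K_\eta$ of all $K$-contact structures $\Phi$ with a given contact form $\eta$. The critical points of the square-norm of this moment map $\Phi\mapsto s_\Phi$ are the \emph{extremal $K$-contact metrics}.

These theorems do not say which values the moment map takes, or whether extremal metrics exist. In the symplectic setting the general existence problem was raised by Apostolov--Dr\u{a}ghici~\cite{ad}. Non-integrable solutions have been obtained by deforming integrable ones (\cite{lej2}, and \cite{lu} in dimension $5$), by gluing~\cite{ver}, and on homogeneous spaces~\cite{dv}. Criteria for existence are known under strong symmetry assumptions. Building on~\cite{don2,cls}, Legendre~\cite{leg} characterized the existence of toric extremal almost-K\"ahler metrics of involutive type by uniform K-stability, and Jubert~\cite{jub} treated an analogous class of metrics on projective bundles over curves.

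The aim of this paper is to determine the image of the moment map on all closed $K$-contact manifolds of dimension at least $5$. The closure of the Reeb flow is a torus. Let $\mu\colon M\to P$ be its moment map onto its moment polytope. For a basic function $f$ and a function $u$ on $P$, the quantity
\[
\F_f(u)=\int_M\Big(\sum_{a,b}u_{ab}(\mu)\,g_\Phi(\nabla\mu_a,\nabla\mu_b)+(s_\Phi-f)\,u(\mu)\Big)dv
\]
does not depend on $\Phi\in\K_\eta$. In the toric case it is the functional of~\cite{don2}. Theorem~\ref{main} says that \emph{$f$ is the transverse Hermitian scalar curvature of some $\Phi\in\K_\eta$ if and only if $\F_f(u)\geq0$ for all convex $u$ of finite energy, with equality only for affine $u$.} The same holds for structures invariant under any larger torus. Theorem~\ref{ricci} is the corresponding statement for the Hermitian Ricci form, with monotone maps in place of convex functions.

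The consequences are drawn in Section~\ref{sec6}. If $\eta$ is quasi-regular, then $P$ is a point, and every basic form representing $2\pi c_1$ is a Hermitian Ricci form. The same is true on every closed symplectic manifold of dimension at least $4$, so that metrics of constant Hermitian scalar curvature always exist there. The obstructions in~\cite{lej1,kl,abl} are derived for structures invariant under a Hamiltonian group action, and we see that this hypothesis cannot be dropped. We also obtain a necessary and sufficient condition for the existence of extremal $K$-contact metrics. Unlike the deformation theorem of~\cite{lu}, our results do not prescribe the transverse almost-complex structure up to diffeomorphism.

The proof has two parts. In Section~\ref{sec4} we change the curvature along the fibres of $\mu$ by means of rapidly rotating perturbations, modelled on Nash's spirals~\cite{nash} and on convex integration~\cite{gro}. (For a different flexibility result, concerning the Riemannian scalar curvature of almost-K\"ahler metrics, see~\cite{kim}.) These perturbations are pointwise changes of variable, which allows us to reach exact smooth solutions with the ordinary inverse function theorem. The remaining directions are treated in Sections~\ref{sec3} and~\ref{sec5} by convex duality. This part is inspired by Donaldson's observation~\cite{don2} that the toric almost-K\"ahler equation is linear.

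\section{Preliminaries}

\subsection{$K$-contact structures}

Let $(M,\eta)$ be a closed connected contact manifold of dimension $2n+1\geq5$ with Reeb field $\xi$. We put $\D=\ker\eta$, $\omega=d\eta$ and $dv=\eta\wedge\omega^n/n!$. All integrals over $M$, and all divergences, refer to $dv$. A \emph{$K$-contact structure} is a $\xi$-invariant, $\omega$-compatible complex structure $\Phi$ on $\D$, extended by $\Phi\xi=0$. Its metric is $g_\Phi=\omega(\cdot,\Phi\cdot)+\eta\otimes\eta$, and $\Delta_\Phi=-\dvg\nabla$. A basic function $h$ determines the field $X_h$ with $\eta(X_h)=h$ and $\iota_{X_h}\omega=-dh$.

We fix a torus $G$ of strict contactomorphisms with $\xi\in\Lie(G)$. The word \emph{invariant} will mean $G$-invariant. Let $\K_\eta^G$ be the space of invariant $K$-contact structures, and $\Omega$ the space of smooth invariant basic $1$-forms. If $\K_\eta\neq\emptyset$, the closure $T$ of the Reeb flow is such a torus, and $\K_\eta^T=\K_\eta$. We fix $\Phi_0\in\K^G_\eta$ and mark the associated objects by the index $0$. Let $\E$ be the bundle of $g_0$-symmetric endomorphisms of $\D$ that anticommute with $\Phi_0$. The map $A\mapsto\Phi_0e^A$ identifies the invariant sections of $\E$ with $\K_\eta^G$.

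\subsection{Hermitian curvature}

Let $\rho_\Phi$ be the transverse Hermitian Ricci form, normalized to represent $2\pi$ times the basic first Chern class, and let $s_\Phi=2\Lambda_\omega\rho_\Phi$. Along a path with velocity $B=\dot\Phi$, Mohsen's formula states that $\dot\rho=d\alpha(\Phi,B)$, where the basic $1$-form $\alpha(\Phi,B)$ is half the transverse Riemannian divergence of $B$ (see \cite[Section 9.5]{gau}, \cite{gpst}, and \cite[Section 4]{lu}). In Darboux coordinates on a local leaf space $\det g=1$ and $g^{-1}\partial_jg=-\Phi\partial_j\Phi$, so
\begin{equation}\label{alpha}
\alpha(\Phi,B)_j=\tfrac12\,\partial_iB^i_j+\tfrac14\tr(B\,\Phi\,\partial_j\Phi).
\end{equation}
Thus the Ricci forms at the two ends of a path differ by $d\Theta$, where $\Theta=\int\alpha(\Phi_\tau,\dot\Phi_\tau)\,d\tau$ is the \emph{transgression} of the path.

For $\gamma\in\Omega$ put $S\gamma=2\Lambda_\omega d\gamma$. By Stokes' theorem,
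\begin{equation}\label{S}
\int_Mh\,S\gamma=-2\int_M\gamma(X_h)
\end{equation}
for basic $h$. Together, \eqref{alpha} and \eqref{S} give the moment map identity of~\cite{lu}. For invariant $h$, the operator $S$ sends $g_0(X_h,\cdot)|_\D$ to $-2\Delta_0h$. Hence $S(\Omega)$ consists of all invariant functions of zero integral.

\subsection{The moment polytope}

Let $1,\mu_1,\dots,\mu_k$ be a basis of the contact Hamiltonians of $\Lie(G)$. Put $\mu=(\mu_a)\colon M\to\R^k$ and $P=\mu(M)$, with interior $P^\circ$. Let $Z_a$ be the $\D$-component of $X_{\mu_a}$. Then $\omega(Z_a,Z_b)=0$, and $\Phi Z_a=-\nabla\mu_a$ for every $\Phi\in\K^G_\eta$. The matrix
\[
H^\Phi_{ab}=g_\Phi(Z_a,Z_b)=g_\Phi(\nabla\mu_a,\nabla\mu_b)
\]
is positive definite exactly on the set $\Mr$ where $\mu$ is a submersion. The complement of $\Mr$ is a finite union of closed submanifolds of codimension at least $2$. The set $\Mf\subset\Mr$ where $G$ acts freely is open and has full measure.

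\begin{lem}\label{polytope}
$P$ is a convex polytope, the fibres of $\mu$ are connected, and $\mu(\Mr)=P^\circ$.
\end{lem}
\begin{proof}
The moment map $t\cdot(1,\mu)$ of the symplectization is proper as a map to an open half-space. By the convexity theorem for such maps \cite{lmtw,bk}, it has convex image and connected fibres, and it is open onto its image. That $P$ is a polytope is shown in~\cite{bg}. Let $\mu(x)\in P^\circ$. By openness and the local normal form, the isotropy weights at $x$ generate the dual of the isotropy algebra as a convex cone. Hence they satisfy a linear relation with all coefficients positive. In the normal form, this relation gives points of the same fibre with finite stabilizer.
\end{proof}

For a smooth map $w\colon P\to\R^k$ we put $Y_w=\sum_aw_a(\mu)Z_a$ and define the \emph{energy}
\begin{equation}\label{energy}
I_\Phi(w)=\int_M\sum_{a,b}\partial_bw_a(\mu)\,H^\Phi_{ab}=\int_M\langle w(\mu),\Delta_\Phi\mu\rangle .
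\end{equation}
Note that $Y_{du}$ is the $\D$-component of $X_{u(\mu)}$.

\begin{lem}\label{variation}
For $B$ tangent to $\K^G_\eta$ at $\Phi$ we have $2\alpha(\Phi,B)(Z_a)=\dvg(BZ_a)$. If $\rho_\Phi=\rho_0+d\gamma$ with $\gamma\in\Omega$, then
\[
2\gamma(Z_a)=\Delta_\Phi\mu_a-\Delta_0\mu_a,\qquad I_\Phi(w)=I_0(w)+2\int_M\gamma(Y_w).
\]
\end{lem}
\begin{proof}
The first formula holds because $B$ is symmetric and $Z_a$ is transversally Killing. Integrating it along a path from $\Phi_0$ to $\Phi$ gives the second formula with the transgression $\Theta$ in place of $\gamma$. Since $\gamma-\Theta$ is closed and invariant, $(\gamma-\Theta)(Z_a)$ is constant. It vanishes at a critical point of $\mu_a$. The third formula now follows from~\eqref{energy}.
\end{proof}

\section{Monotone maps on the moment polytope}\label{sec3}

A map $w\colon P^\circ\to\R^k$ is \emph{monotone} if $\langle w(y)-w(z),y-z\rangle\geq0$ for all $y,z$. We use the following standard facts (see~\cite{aa}). Monotone maps are locally bounded and continuous almost everywhere. Up to null sets, they are the locally integrable maps whose symmetrized derivative is a non-negative measure. Those for which $\sum w_a\,dy_a$ is closed are the gradients of convex functions. If both $w$ and $-w$ are monotone, then $w$ is \emph{rigid}, that is, affine with skew-symmetric linear part.

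For monotone $w$ we define $I_\Phi(w)\in[0,\infty]$ as the first integral in \eqref{energy}, taken over $\Mr$. There the measure $\partial_bw_a+\partial_aw_b$ can be pulled back by the submersion $\mu$. Finiteness of the energy does not depend on $\Phi$.

We treat the Ricci form and the scalar curvature together. Throughout Sections~\ref{sec3}--\ref{sec5}, $\N$ is one of the two subspaces $0$ and $\ker S$ of $\Omega$. A \emph{test map} is a monotone map, required to be a gradient if $\N=\ker S$. Let $\Rig$ be the vector space of rigid test maps. Finally, put
\[
\B=\{\gamma\in\Omega\mid\gamma(Z_a)=0\text{ for all }a,\ \operatorname{supp}\gamma\subset\Mf\}.
\]
Cutting off shows that every $\gamma\in\Omega$ vanishing on the $Z_a$ lies in the $L^p$-closure of $\B$, for $p<\infty$. We say that a form $\gamma$ \emph{annihilates} a section $Y$ of $\D$ if $\int_M\gamma(Y)=0$.

\subsection{Changing the Gradients of the Moment Map}

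\begin{defn}
A tuple $U=(U_1,\dots,U_k)$ of smooth invariant sections of $\D$ with compact support in $\Mr$ is \emph{admissible} if the matrix $K(U)_{ab}=d\mu_b(U_a)$ is symmetric. Let $\gamma_U\in\Omega$ be the form that vanishes on the $g_0$-orthogonal complement of the orbits and satisfies $2\gamma_U(Z_a)=-\dvg U_a$.
\end{defn}

For locally integrable $w$ we have, in the sense of distributions,
\begin{equation}\label{pairing}
2\int_M\gamma_U(Y_w)=\int_M\sum_{a,b}\partial_bw_a(\mu)\,K(U)_{ab}.
\end{equation}

\begin{lem}\label{modify}
Let $\Phi\in\K_\eta^G$, and let $U$ be admissible with $H^\Phi+K(U)>0$ on $\Mr$. Then there is a smooth path $\Phi_t\in\K^G_\eta$, $t\in[0,1]$, starting at $\Phi$, with $\Delta_{\Phi_t}\mu_a=\Delta_\Phi\mu_a-t\dvg U_a$.
\end{lem}
\begin{proof}
We work on $\Mr$. Let $\mathcal V$ be the isotropic bundle spanned by the $Z_a$, and let $V_a=\nabla\mu_a+tU_a$. The matrix $H'=(\omega(V_a,Z_b))=H^\Phi+tK(U)$ is symmetric and positive definite. Put $O=(\omega(V_a,V_b))$ and
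\[
V_a'=V_a+\tfrac12\sum_b(OH'^{-1})_{ab}Z_b .
\]
Then $\omega(V'_a,V'_b)=0$. On the span of the $Z_a$ and $V'_a$, define $\Phi_tV'_a=Z_a$ and $\Phi_tZ_a=-V'_a$. The symplectic complement of this span is canonically isomorphic to $\mathcal V^\omega/\mathcal V$, and there we use the complex structure induced by $\Phi$.

The resulting $\Phi_t$ is compatible and invariant, and it equals $\Phi$ wherever $tU=0$. So it extends to $M$. The gradient of $\mu_a$ is now $V_a'$, and invariant sections of $\mathcal V$ are divergence-free.
\end{proof}

\begin{lem}\label{duality}
Let $Y$ be an integrable invariant section of $\D$ annihilated by $\B+\N$. Suppose that $\int_M\gamma_U(Y)\geq0$ for all admissible $U$ with $K(U)\geq0$. Then $Y=Y_w$ for a test map $w$.
\end{lem}
\begin{proof}
Since $\B$ annihilates $Y$, we have $Y=\sum w_aZ_a$ almost everywhere, with invariant functions $w_a\in L^1_{\mathrm{loc}}(\Mr)$. Let $U$ have a single non-zero entry $U_a$, tangent to the fibres of $\mu$. Then $K(\pm U)=0$, so $\int_M w_a\dvg U_a=0$. By averaging, this also holds for non-invariant $U_a$. Thus $w_a$ is locally a function of $\mu$ on $\Mr$. Almost every value of $\mu$ is regular, so Lemma~\ref{polytope} shows that $Y=Y_w$ with $w\in L^1_{\mathrm{loc}}(P^\circ)$.

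Every invariant symmetric matrix function $K$ with compact support in $\Mr$ is of the form $K(U)$. Hence \eqref{pairing} and Lemma~\ref{polytope} show that $w$ is monotone.

Suppose that $\N=\ker S$. For an invariant $2$-form $\psi$ on $M$, define $\kappa\in\Omega$ by $\kappa(v)=g_0(d^*\psi,\iota_v\omega)$. Then $\kappa$ annihilates every $X_h$, so $S\kappa=0$ by \eqref{S}. Therefore $\kappa$ annihilates $Y$. As $\psi$ is arbitrary, $\iota_Y\omega=-\sum w_a(\mu)\,d\mu_a$ is closed, and $w$ is a gradient.
\end{proof}

\subsection{Approximation of Test Maps}

Let $w$ be monotone and $Q\subset P^\circ$ compact. Choose $c>0$ such that the closed $c$-neighbourhood $Q'$ of $Q$ lies in $P^\circ$. Monotonicity at the points $y$ and $z+c\,w(y)/|w(y)|$ gives
\begin{equation}\label{coercive}
\langle w(y),y-z\rangle\geq c\,|w(y)|-\operatorname{diam}(P)\sup_{Q'}|w|\qquad(y\in P^\circ,\ z\in Q).
\end{equation}
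Call a bounded map $v\colon\mu^{-1}(P^\circ)\to\R^k$ \emph{inward} if, for some $\tau>0$, the map $\mu+\tau v$ takes values in a compact subset of $P^\circ$. In this case \eqref{coercive} gives
\begin{equation}\label{inward}
\langle w(\mu),v\rangle\leq-c\,|w(\mu)|+C\sup_{Q'}|w|,
\end{equation}
where $c,C>0$ and the compact set $Q'\subset P^\circ$ depend only on $v$.

Write $P=\bigcap\{\ell_i\geq0\}$ with one affine function $\ell_i$ for each facet. Put $m_i=\ell_i(\mu)$ and $m=\prod m_i$. In the rest of this section we use the metric $g_0$.

\begin{lem}\label{inwardlem}
The maps $-\Delta_0\mu$ and $d\mu(\nabla\log m)$ are inward.
\end{lem}
\begin{proof}
A bounded map $v$ is inward if, for each $j$, the function $d\ell_j(v)$ has a positive lower bound near $F_j=\{m_j=0\}$. The set $F_j$ is the zero set of the Killing field $X_{m_j}$, whose linearization there is $\Phi_0\Hess m_j$. Hence $F_j$ is a submanifold, and $\Hess m_j$ is positive definite on its normal bundle. This gives $-\Delta_0m_j>0$ on $F_j$, which is the first claim.

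Now let $v=\sum_i d\mu(\nabla m_i)/m_i$. For any affine function $m'$ of $\mu$, the field $\nabla m'=-\Phi_0X_{m'}$ is tangent to $F_i$. So $q=g_0(\nabla m',\nabla m_i)$ vanishes to second order along $F_i$, and $q/m_i$ is bounded. Thus $v$ is bounded.

Take $m'=m_j$ and let $x\to x_0\in F_j$. If $i=j$, then $q/m_i$ has a positive lower bound. If $x_0\notin F_i$, then $q/m_i\to0$. If $x_0\in F_i$, then $\Hess m_i$ and $\Hess m_j$ are commuting non-negative operators at $x_0$. Hence $\Hess q=2\Hess m_i\Hess m_j\geq0$ at $x_0$, and Taylor expansion normal to $F_i$ gives $\liminf q/m_i\geq0$. Summing over $i$, we find $\liminf d\ell_j(v)>0$.
\end{proof}

\begin{prop}\label{approx}
Let $w$ be a test map of finite energy. Then $w(\mu)\in L^1(M)$, and there are smooth test maps $w_j$ on $P$ with $w_j(\mu)\to w(\mu)$ in $L^1$ and $I_0(w_j)\to I_0(w)$. If $w=du$, we may take $w_j=du_j$ with $u_j(\mu)\to u(\mu)$ in $L^1$.
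\end{prop}
\begin{proof}
Let $0\leq\chi\leq1$ be smooth with compact support in $\mu^{-1}(P^\circ)$. Then
\begin{equation}\label{parts}
\int_M\chi\,\langle w(\mu),\Delta_0\mu\rangle\leq I_0(w)+\int_M\langle w(\mu),d\mu(\nabla\chi)\rangle .
\end{equation}
If $\chi$ is supported in $\Mr$, this is integration by parts. In general $w(\mu)$ is bounded on the support of $\chi$, and we cut off near $M\setminus\Mr$ by functions whose gradients tend to $0$ in $L^1$.

Take $\chi=\zeta(\sigma\log m)$, where $\zeta$ is non-decreasing, vanishes on $(-\infty,-2]$, and equals $1$ on $[-1,\infty)$. By Lemma~\ref{inwardlem} and \eqref{inward}, the last integral in \eqref{parts} is at most $C\sigma$, and $\langle w(\mu),\Delta_0\mu\rangle\geq c|w(\mu)|-C$. Letting $\sigma\to0$, Fatou's lemma gives
\[
w(\mu)\in L^1(M),\qquad\int_M\langle w(\mu),\Delta_0\mu\rangle\leq I_0(w).
\]

Let $\vartheta$ be a smooth probability density with compact support in $P^\circ$. For $j\geq2$ put
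\[
w_j(y)=\int w(y')\,\vartheta(z)\,dz,\qquad y'=y+(z-y)/j .
\]
This is a test map, smooth near $P$, and $w_j\to w$ almost everywhere. By \eqref{coercive} and monotonicity,
\[
c|w(y')|-C\leq\langle w(y'),y'-z\rangle\leq(1-1/j)\langle w(y),y-z\rangle ,
\]
so $|w(y')|\leq C(1+|w(y)|)$. Dominated convergence and \eqref{energy} give $w_j(\mu)\to w(\mu)$ in $L^1$ and $\lim I_0(w_j)\leq I_0(w)$. Equality follows from lower semicontinuity of the energy. If $w=du$, take $u_j(y)=(1-1/j)^{-1}\int u(y')\vartheta(z)\,dz$ and use $|u|\leq C(1+|du|)$.
\end{proof}

\section{Corrugations of $K$-contact structures}\label{sec4}

In this section we show that any element of $d\B$, however large, can be added to the Ricci form. This is where we use $n\geq2$.

\subsection{A Pointwise Change of Variable}

Write $\rho(A)$ for the Ricci form of $\Phi_0e^A$, and let $N$ be a finite-dimensional vector space. By an \emph{operator} we mean a $G$-equivariant rule assigning a basic $1$-form $R(A,t)$ to a basic section $A$ of $\E$ and $t\in N$, which in transverse Darboux charts has the form
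\[
R(A,t)=R_1(x,A,t)\,\partial A+R_0(x,A,t)
\]
with smooth coefficients. Its \emph{size} on a compact set $Q\subset\E\times N$ is the supremum over $Q$, in a fixed finite atlas, of $R_0$, $R_1$ and their first derivatives in $(A,t)$. Derivatives in $x$ are not counted.

\begin{lem}\label{corrugation}
Let $N\subset\B$ be finite-dimensional, $Q\subset\E\times N$ compact, and $\sigma>0$. There are a smooth equivariant fibre-preserving map $\Psi\colon\E\times N\to\E$ and an operator $R$ such that
\[
\rho\big(\Psi(A,\gamma)\big)=\rho(A)+d\big(\gamma+R(A,\gamma)\big)
\]
for all smooth invariant $A$ and all $\gamma\in N$. Moreover, on $Q$ we have $|\Psi(A,\gamma)-A|<\sigma$ and $R$ has size less than $\sigma$.
\end{lem}
\begin{proof}
The forms in $N$ are pulled back from a compact subset of $\Mf/G$. Using a partition of unity, we write $\gamma\in N$ as a finite sum of terms $b\,d\varphi$ of the following kind. The function $\varphi$ is a coordinate on a ball in $\Mf/G$, with preimage $\mathcal O\subset M$. The invariant function $b$ depends linearly on $\gamma$. There is a fixed invariant $\chi\in C_c^\infty(\mathcal O)$ with $\chi b=b$. We first treat one such term.

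For $x\in\mathcal O$ and a compatible complex structure $J$ on $\D_x$, the space
\[
\{v\in\D_x\mid d\varphi(v)=d\varphi(Jv)=0\}
\]
has complex dimension $n-1\geq1$. The pairs $(x,J)$ form, modulo the free action of $G$, a contractible manifold. So we can choose a $g_J$-unit vector $e(x,J)$ in this space, smoothly and equivariantly. Let $\Pi$ be the $g_J$-orthogonal projection onto the span of $e$ and $Je$. Define $E$ by $Ee=e$, $EJe=-Je$ and $E=E\Pi$. Then $E$ and $JE$ are symmetric and anticommute with $J$. Put
\[
E_\theta=\chi\cos\theta\;E-4b\sin\theta\;JE,\qquad J_\tau=J\exp(\tau\lambda^{-1}E_\theta),\qquad\theta=\lambda^2\varphi(x),
\]
for $\tau\in[0,1]$ and $\lambda$ large. The map $J\mapsto J_1$ extends by the identity outside $\mathcal O$. In the coordinate $A$ it defines a map $\Psi=A+O(\lambda^{-1})$.

We now substitute $J=\Phi_0e^{A(x)}$ and compute the transgression of the path $J_\tau$ from \eqref{alpha}, with $B=\partial_\tau J_\tau=\lambda^{-1}J_\tau E_\theta$. Consider first the terms in which the derivative does not fall on $\theta$. Their sum is $\lambda^{-1}$ times an operator whose coefficients are smooth in $(x,A,\gamma,\theta,\lambda^{-1})$, up to $\lambda^{-1}=0$, and periodic in $\theta$. The remaining terms are
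\[
\tfrac12\lambda^2\,d\varphi\circ\partial_\theta B+\tfrac14\lambda^2\tr(BJ_\tau\partial_\theta J_\tau)\,d\varphi .
\]
The first vanishes identically, because for every $\theta$ the image of $B$ lies in the image of $\Pi$, which is contained in $\ker d\varphi$. For the second, the relations $E^2=(JE)^2=\Pi$ and $EJE=-J\Pi$ give
\[
E_\theta\,\partial_\theta E_\theta=(16b^2-\chi^2)\sin\theta\cos\theta\;\Pi+4\chi b\,J\Pi .
\]
Therefore
\[
\tfrac14\lambda^2\tr(BJ_\tau\partial_\theta J_\tau)=-\tfrac{\tau}4\tr(JE_\theta\,\partial_\theta E_\theta)+O(\lambda^{-1})=2\tau b+O(\lambda^{-1}),
\]
where the error is again $\lambda^{-1}$ times a smooth function, periodic in $\theta$. Integrating over $\tau$, we see that the transgression is $b\,d\varphi$ plus an operator of size $O(\lambda^{-1})$ on every compact set.

Finally, apply this construction to the terms of $\gamma$ one after another. At each step the map $\Psi'$ built so far is fixed. By the chain rule, the new remainder evaluated at $\Psi'(A,\gamma)$ is again an operator of size $O(\lambda^{-1})$ on $Q$. It suffices to choose each $\lambda$ large enough in turn.
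\end{proof}

\subsection{Exact Solutions}

Fix $2n+1<p<\infty$.

\begin{prop}\label{open}
For every $\Phi_0\in\K^G_\eta$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose that $\gamma\in\Omega$ annihilates $Y_w$ for all $w\in\Rig$, and that its $L^p$-distance from $\B+\N$ is less than $\delta$. Then there is $\Phi\in\K^G_\eta$ with $\|\Phi-\Phi_0\|_{C^0}<\varepsilon$ and $\rho_\Phi\in\rho_0+d(\gamma+\N)$.
\end{prop}
\begin{proof}
We identify $\D$ with $\D^*$ by $g_0$, and all function spaces consist of invariant sections. Let $\beta(A)$ be the transgression of the path $\Phi_0e^{\tau A}$. It is an operator with $\beta(0)=0$ and $\rho(A)=\rho_0+d\beta(A)$. Its linearization at $0$ is $LA=\alpha(\Phi_0,\Phi_0A)$.

\emph{Step 1: the cokernel.} The symbol of $L$ at $0\neq\zeta\in\D^*$ is a multiple of $A\mapsto\zeta\circ\Phi_0A$. It is onto, because a complex symmetric matrix can send a given non-zero vector to any vector. Extend $L$ to all sections using derivatives along $\D$. Then $LL^*-\mathfrak L_\xi^2$ is elliptic on $M$, self-adjoint and equivariant, and it equals $LL^*$ on invariant sections. So the space $\mathfrak k$ of invariant sections killed by $L^*$ is finite-dimensional and smooth, and $LL^*\colon W^{2,p}\cap\mathfrak k^\perp\to L^p\cap\mathfrak k^\perp$ is an isomorphism.

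Let $\mathfrak k_0\subset\mathfrak k$ be the subspace annihilated by $\B+\N$, and let $Y\in\mathfrak k_0$. Then $Y$ is tangent to the orbits. Given an admissible $U$, apply Lemma~\ref{modify} to $\Phi_0$ and a small multiple of $U$, and differentiate at $t=0$. By Lemma~\ref{variation} we obtain $A$ such that $LA$ and $\gamma_U$ agree on the $Z_a$. Hence $\gamma_U$ annihilates $Y$. Lemma~\ref{duality}, applied to $\pm Y$, gives $Y=Y_w$ with $w\in\Rig$.

Choose finite-dimensional subspaces $N_1\subset\B$ and $N_2\subset\N$ such that the $L^2$-pairing identifies $N_1\oplus N_2\oplus\mathfrak k_0$ with $\mathfrak k^*$. Then
\begin{gather*}
F\colon(W^{2,p}\cap\mathfrak k^\perp)\times N_1\times N_2\times\mathfrak k_0\to L^p,\\
F(\psi,t_1,t_2,t_3)=\beta(L^*\psi)+t_1-t_2-t_3,
\end{gather*}
is a $C^1$ map, since $W^{1,p}\subset C^0$. It satisfies $F(0)=0$, and $DF(0)$ is invertible. By the contraction principle, for each small $r>0$ there is $\delta>0$ such that
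\begin{equation}\label{perturbed}
F+\widetilde R=\gamma'
\end{equation}
has a solution in the closed ball of radius $r$ whenever $\|\gamma'\|_{L^p}\leq\delta$ and $\widetilde R$ has $C^1$-norm at most $\delta$ on that ball. The numbers $r$ and $\delta$ will depend only on $\Phi_0$ and $\varepsilon$.

\emph{Step 2: solving.} Write $\gamma=\gamma_0+\kappa+\gamma'$ with $\gamma_0\in\B$, $\kappa\in\N$ and $\|\gamma'\|_{L^p}<\delta$. Apply Lemma~\ref{corrugation} with $N=\R\gamma_0+N_1$ and
\[
Q=\{(A,\gamma_0+t_1)\mid|A|\leq1,\ |t_1|\leq1\}.
\]
Put $\widetilde R=R(L^*\psi,\gamma_0+t_1)$. Since $R$ is affine in $\partial A$ and $W^{1,p}\subset C^0$, the $C^1$-norm of $\widetilde R$ on the ball is $O(\sigma)$. So \eqref{perturbed} has a solution if $\sigma$ is small.

In a transverse chart, \eqref{perturbed} is a system of the form $a(x,\psi,\partial\psi)\,\partial^2\psi=a'(x,\psi,\partial\psi)$ with smooth coefficients. If $r$ and $\sigma$ are small, $a$ is uniformly close to the leading coefficient of $LL^*$, so the system is elliptic. The solution lies in $W^{2,p}$ and has H\"older continuous first derivatives. By Schauder theory it is smooth.

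Let $\Phi=\Phi_0\exp\Psi(L^*\psi,\gamma_0+t_1)$. For $r$ and $\sigma$ small it is $\varepsilon$-close to $\Phi_0$. By Lemma~\ref{corrugation} and \eqref{perturbed},
\[
\rho_\Phi=\rho_0+d\big(\beta(L^*\psi)+\gamma_0+t_1+\widetilde R\big)=\rho_0+d(\gamma-\kappa+t_2+t_3).
\]
Rigid maps have zero energy. So by Lemma~\ref{variation}, the form $\gamma-\kappa+t_2+t_3$ annihilates $\mathfrak k_0$. The forms $\gamma$, $\kappa$ and $t_2$ do so as well. Since $t_3\in\mathfrak k_0$, it follows that $t_3=0$.
\end{proof}

\section{The image of the moment map}\label{sec5}

For $\gamma\in\Omega$ and a smooth invariant function $f$ we define
\[
\F_\gamma(w)=I_0(w)+2\int_M\gamma(Y_w),\qquad\F_f(u)=I_0(du)+\int_M(s_0-f)\,u(\mu).
\]
By Proposition~\ref{approx}, these make sense for monotone $w$ and convex $u$ of finite energy. By Lemma~\ref{variation} and \eqref{S}, for smooth $u$ and then by approximation, $\F_f$ is independent of $\Phi_0$. Also $\F_f(u)=\F_\gamma(du)$ whenever $S\gamma=f-s_0$.

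\begin{thm}\label{main}
Let $(M,\eta)$ be a closed connected contact manifold of dimension at least $5$, let $G$ be a torus of strict contactomorphisms containing the Reeb flow, and let $\Phi_0\in\K_\eta^G$. For a smooth invariant function $f$ the following are equivalent:
\begin{enumerate}
\item[(i)] $f=s_\Phi$ for some $\Phi\in\K^G_\eta$.
\item[(ii)] There is $\varepsilon>0$ such that $\F_f(u)\geq\varepsilon I_0(du)$ for all smooth convex $u$ on $P$.
\item[(iii)] $\F_f(u)\geq0$ for all convex $u$ on $P^\circ$ with $I_0(du)<\infty$, and equality holds only for affine $u$.
\end{enumerate}
\end{thm}

For $G=T$ this describes the image of the moment map on all of $\K_\eta$. In particular the image is convex, and whether $f$ belongs to it depends only on the measure $\mu_*(f\,dv)$.

\begin{thm}\label{ricci}
In the same setting, let $\gamma\in\Omega$. Then $\rho_0+d\gamma=\rho_\Phi$ for some $\Phi\in\K^G_\eta$ if and only if there is $\varepsilon>0$ such that $\F_\gamma(w)\geq\varepsilon I_0(w)$ for all smooth monotone $w\colon P\to\R^k$.
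\end{thm}

Both theorems rest on the following statement.

\begin{prop}\label{exist}
Let $\gamma\in\Omega$ and $0<\varepsilon<1$. If $\F_\gamma(w)\geq\varepsilon I_0(w)$ for all smooth test maps $w$, then $\rho_\Phi\in\rho_0+d(\gamma+\N)$ for some $\Phi\in\K_\eta^G$.
\end{prop}
\begin{proof}
By Proposition~\ref{approx}, the inequality holds for all test maps of finite energy. Applied to $\pm w$ with $w\in\Rig$, it shows that $\gamma$ annihilates $Y_w$. We claim that $\gamma$ lies in the $L^p$-closure of the convex set
\[
\mathcal W=\B+\N+\{\gamma_U\mid U\text{ admissible},\ K(U)\geq-(1-\varepsilon)H^0\}.
\]

Otherwise, the Hahn--Banach theorem gives an invariant section $Y\in L^{p/(p-1)}$ of $\D$ with
\[
\int_M\gamma(Y)<\inf_{\kappa\in\mathcal W}\int_M\kappa(Y).
\]
The infimum is then finite, so $Y$ satisfies the hypotheses of Lemma~\ref{duality}. Thus $Y=Y_w$ for a test map $w$. Take $U_a=-(1-\varepsilon)\chi\nabla\mu_a$, where the invariant cut-off $\chi\in C^\infty_c(\Mr)$ increases to $1$. By \eqref{pairing} we obtain
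\[
2\int_M\gamma(Y_w)<-(1-\varepsilon)I_0(w).
\]
So $w$ has finite energy and $\F_\gamma(w)<\varepsilon I_0(w)$. This contradiction proves the claim.

Choose a $C^0$-neighbourhood of $\Phi_0$ on which $H^\Phi\geq(1-\varepsilon/2)H^0$, and let $\delta$ be the corresponding number from Proposition~\ref{open}. By the claim, there is an admissible $U$ with $K(U)\geq-(1-\varepsilon)H^0$ such that $\gamma-\gamma_U$ has distance less than $\delta$ from $\B+\N$. By \eqref{pairing}, $\gamma_U$ annihilates $Y_w$ for $w\in\Rig$. Hence Proposition~\ref{open} gives $\Phi'$ with
\[
\rho_{\Phi'}\in\rho_0+d(\gamma-\gamma_U+\N),\qquad H^{\Phi'}+K(U)\geq\tfrac\varepsilon2H^0 .
\]

Apply Lemma~\ref{modify} to $\Phi'$ and $U$. Let $\Phi''$ be the endpoint of the path and $\Theta$ its transgression. By Lemma~\ref{variation} we have $2\Theta(Z_a)=-\dvg U_a$. So $\gamma_U-\Theta$ vanishes on the $Z_a$, and therefore lies in the closure of $\B$. A second application of Proposition~\ref{open}, now at $\Phi''$, gives $\Phi$ with
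\[
\rho_\Phi\in\rho_{\Phi''}+d(\gamma_U-\Theta+\N)=\rho_0+d(\gamma+\N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ricci}]
If $\rho_\Phi=\rho_0+d\gamma$, then $\F_\gamma=I_\Phi$ by Lemma~\ref{variation}, and $g_\Phi\geq\varepsilon g_0$ for some $\varepsilon>0$. The converse is Proposition~\ref{exist} with $\N=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $f=s_\Phi$, then $\F_f(u)=I_\Phi(du)$, which gives (ii). Conversely, (ii) for $u=\pm1$ shows that $f-s_0$ has zero integral. So $f-s_0=S\gamma$ for some $\gamma\in\Omega$, and Proposition~\ref{exist} with $\N=\ker S$ gives (i).

By Proposition~\ref{approx}, the inequality in (ii) extends to all convex functions of finite energy. By Lemma~\ref{polytope}, only affine functions have zero energy. So (ii) implies (iii).

For the remaining implication we use a compactness argument, as in the toric case \cite{don2,cls}. Suppose that (iii) holds and (ii) fails, and fix $y_0\in P^\circ$. Since $\F_f$ vanishes on affine functions, there are smooth convex $u_j$ with
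\[
u_j\geq u_j(y_0)=0,\qquad I_0(du_j)=1,\qquad\F_f(u_j)\to0 .
\]
By Lemma~\ref{polytope}, the energy bounds the integral of $\tr\Hess u_j$ over each compact subset of $P^\circ$. So the $u_j$ and $du_j$ are locally uniformly bounded. Then \eqref{energy} and \eqref{inward}, with $v=-\Delta_0\mu$, bound $du_j(\mu)$ in $L^1$. Thus $u_j(\mu)$ is bounded in $W^{1,1}(M)$.

Along a subsequence, $u_j\to u$ locally uniformly and $u_j(\mu)\to u(\mu)$ in $L^1$. The limit satisfies $I_0(du)\leq1$ and $\int_M(f-s_0)u(\mu)=1$. So $\F_f(u)\leq0$ and $u\neq0$. As $u\geq u(y_0)=0$, the function $u$ is not affine. This contradicts (iii).
\end{proof}

\section{Existence of extremal $K$-contact metrics}\label{sec6}

We begin with the case in which there is no obstruction. Recall that $\eta$ is \emph{quasi-regular} if $T$ is a circle.

\begin{cor}\label{quasi}
Let $(M,\eta,\Phi_0)$ be a closed connected quasi-regular $K$-contact manifold of dimension at least $5$. Every basic $2$-form in the basic cohomology class of $\rho_0$ is the Ricci form of some $\Phi\in\K_\eta$. Every basic function with the same integral as $s_0$ is the scalar curvature of some $\Phi\in\K_\eta$. In both cases $\Phi$ can be chosen arbitrarily $C^0$-close to $\Phi_0$.

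The same statements hold for compatible almost-complex structures on any closed connected symplectic manifold of dimension at least $4$.
\end{cor}
\begin{proof}
Take $G=T$. Then $k=0$ and $\B$ is $L^p$-dense in $\Omega$. So Proposition~\ref{open} with $\N=0$ applies to every $\gamma\in\Omega$, and $S(\Omega)$ contains all basic functions of zero integral.

On a symplectic manifold, take $\D=TM$, $G$ trivial, and $\B=\Omega$ the space of all $1$-forms. The proofs in Section~\ref{sec4} apply with $\mathfrak L_\xi$ omitted. In this case $\mathfrak k_0=0$, so Section~\ref{sec3} is not needed.
\end{proof}

Thus all these manifolds admit metrics of constant Hermitian scalar curvature. If $2\pi c_1=\lambda[\omega]$, they admit Hermite--Einstein metrics, that is, solutions of $\rho=\lambda\omega$.

For general $\eta$, let $z_G$ be the $L^2$-projection of $s_0$ onto the affine functions of $\mu$. It is independent of $\Phi_0$, and it is constant exactly when the $K$-contact Futaki invariant of $G$ vanishes~\cite{lu}. Call $G$ \emph{stable} if $f=z_G$ satisfies condition (iii) of Theorem~\ref{main}.

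\begin{cor}
A closed connected $K$-contact manifold of dimension at least $5$ has an extremal metric in $\K_\eta$ if and only if some torus $G\supset T$ of strict contactomorphisms is stable. It has one of constant transverse Hermitian scalar curvature if and only if $T$ is stable and $z_T$ is constant.
\end{cor}
\begin{proof}
By~\cite{lu}, $\Phi$ is extremal exactly when $X_{s_\Phi}$ is Killing. In that case the flows of $\xi$ and $X_{s_\Phi}$ generate a dense subgroup of a torus $G$ with $\Phi\in\K^G_\eta$ and $s_\Phi=z_G$. Conversely, every $\Phi\in\K^G_\eta$ with $s_\Phi=z_G$ is extremal. Now apply Theorem~\ref{main}.
\end{proof}

In the Einstein case only the Futaki invariant remains. For toric K\"ahler and Sasakian manifolds, the corresponding results are due to Wang--Zhu~\cite{wz} and Futaki--Ono--Wang~\cite{fow}.

\begin{cor}
In the setting of Theorem~\ref{main}, suppose that $\rho_0$ is basic cohomologous to $\lambda\omega$. Then $\rho_\Phi=\lambda\omega$ for some $\Phi\in\K_\eta^G$ if and only if the Futaki invariant of $G$ vanishes.
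\end{cor}
\begin{proof}
Necessity is clear, and by Corollary~\ref{quasi} we may assume $k\geq1$. Write $\lambda\omega=\rho_0+d\gamma$ with $\gamma\in\Omega$, and put $\nu_a=\Delta_0\mu_a+2\gamma(Z_a)$. The local identity $d\Delta_0\mu_a=-2\iota_{Z_a}\rho_0$ for Killing potentials~\cite{lej1} gives $d\nu_a=2\lambda\,d\mu_a$. By \eqref{S} we have $\int_M\nu_a=\int_M\mu_a(s_0-2n\lambda)$, which vanishes by hypothesis. So $\nu=2\lambda(\mu-\bar\mu)$, where $\bar\mu\in P^\circ$ is the mean of $\mu$. At a maximum of $\mu_1$ we have $\nu_1=\Delta_0\mu_1>0$, so $\lambda>0$. Therefore
\begin{align*}
\F_\gamma(w)&=2\lambda\int_M\langle w(\mu),\mu-\bar\mu\rangle\\
&=\frac{\lambda}{\operatorname{Vol}M}\iint_{M\times M}\langle w(\mu(x))-w(\mu(x')),\mu(x)-\mu(x')\rangle .
\end{align*}

Suppose that the condition of Theorem~\ref{ricci} fails. Both $\F_\gamma$ and $I_0$ vanish on rigid maps, and $I_0(w)\leq C\|w(\mu)\|_{L^1}$. So there are smooth monotone $w_j$ with $\|w_j(\mu)\|_{L^1}=1$ and $\F_\gamma(w_j)\to0$ that are $L^2$-orthogonal to the rigid maps on a fixed ball in $P^\circ$.

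A sequence of monotone maps that is bounded in $L^1_{\mathrm{loc}}$ is locally uniformly bounded. A subsequence converges almost everywhere to a monotone map, and does so locally uniformly if the limit is continuous (see~\cite{aa}). By Fatou's lemma applied to the double integral, our limit is rigid, and hence zero. Now \eqref{coercive} with $z=\bar\mu$ gives $\liminf\F_\gamma(w_j)\geq2\lambda c>0$, a contradiction.
\end{proof}

\begin{ex}
On $S^{2n+1}$, consider the weighted contact form whose Reeb field has weights $a_0,\dots,a_n>0$. The Futaki invariant of the standard torus vanishes only when all weights are equal~\cite{bgs}. If the weights are rationally independent, this torus is $T$, so no structure in $\K_\eta$ has constant scalar curvature. If their ratios are rational and $n\geq2$, Corollary~\ref{quasi} gives a Hermite--Einstein $K$-contact structure.

For $n=1$ and weights $(1,2)$, the leaf space is a teardrop orbifold, which has no metric of constant curvature. So Theorems~\ref{main} and~\ref{ricci} fail in dimension $3$.
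\end{ex}

\end{document}
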